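\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{Universality for the Schur Form and Invariant Subspaces of non-Hermitian Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
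\maketitle

\begin{abstract}
We show that the Schur form of a random matrix with i.i.d.\ real or complex entries, and the orthogonal projections onto its spectral subspaces, have universal limits in the sense of strong convergence. For instance, when the eigenvalues are ordered by modulus, the operator norm of the strictly upper triangular part tends to $\sqrt{e}$. The proof rests on a dimension-free resolvent bound which holds simultaneously for the restrictions of the matrix to all of its invariant subspaces.
\end{abstract}

\section{Introduction}
\subsection{Overview}
Every complex $N\times N$ matrix has a Schur decomposition
\begin{align}
X=U(\Lambda+T)U^{*},\label{eq:schur}
\end{align}
with $U$ unitary, $\Lambda$ diagonal and $T$ strictly upper triangular. The matrix $T$ vanishes exactly when $X$ is normal, and the leading columns of $U$ span invariant subspaces of $X$. For $B\subset\C$, let $V_{B}$ be the sum of the generalised eigenspaces of $X$ with eigenvalues in $B$, and let $P_{B}$ be the orthogonal projection onto $V_{B}$. When $X$ has centred i.i.d.\ entries of variance $1/N$, the circular law \cite{TV10} describes $\Lambda$. This paper is about $T$ and $P_{B}$.

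For the complex Ginibre ensemble, a change of variables due to Dyson (see \cite{Mehta}) shows that $T$ can be taken to have independent Gaussian entries. Dykema--Haagerup \cite{DH04} identified its limit in $*$-moments, the quasinilpotent DT-operator $\sT$, and proved that
\begin{align}
\tau\bigl((\sT^{*}\sT)^{n}\bigr)=\frac{n^{n}}{(n+1)!},\qquad\|\sT\|=\sqrt{e}.\label{eq:DH}
\end{align}
They used the Gaussian Schur form to construct invariant subspaces of Voiculescu's circular operator \cite{DH01,DH04}. Following earlier work of Haagerup \cite{Haa}, Haagerup--Schultz \cite{HS} constructed the analogue of $P_{B}$ for every operator in a II$_{1}$ factor. The associated triangular forms are studied in \cite{DSZ,DNZ}, and the angles between these subspaces in \cite{DK1,DK2}.

For general entries Dyson's change of variables is not available. Much is known about individual eigenvectors, or boundedly many of them. Rudelson--Vershynin \cite{RV} proved delocalisation, Dubova--Yang--Yau--Yin \cite{DYYY} proved Gaussian statistics, and Cipolloni--Erd\H{o}s--Xu \cite{CEX} obtained the optimal decay of the overlap between two eigenvectors (see \cite{BZ} for invariant ensembles). Such results do not determine $V_{B}$, whose dimension is of order $N$: two large families of vectors can be almost orthogonal pair by pair and still have spans that intersect.

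In another direction, the theory of strong convergence \cite{HT,And,BBvH,BvH} gives the limiting norm of any polynomial in $X$ and $X^{*}$. But $P_{B}$ is a discontinuous function of $X$, and convergence of matrices does not in general imply convergence of their invariant projections (see \cite[Chapter 11]{Spe}). Contour integration does not help directly, since the contour has to cross the bulk of the spectrum. To our knowledge it has remained open whether \eqref{eq:DH} describes $T$ for general entries, and whether the subspaces belonging to two separated regions of the bulk stay at a positive angle. We answer both questions affirmatively.

\subsection{Main Results}
\paragraph{Notation} We write $\|\cdot\|$ for the operator norm, $\spec$ for the spectrum and $\tr$ for the normalised trace. Inner products are linear in the first argument. The \emph{closed} unit disk is $\D$, and $\mu$ is the uniform probability measure on it. The letter $C$ stands for constants independent of $N$, and ``with high probability'' means with probability tending to one. All C$^{*}$-algebras are unital. The letter $c$ is reserved for a circular operator in a von Neumann algebra with faithful normal trace $\tau$, normalised by $\tau(c^{*}c)=1$. A sequence of tuples $\mathbf{Y}_{N}$ \emph{converges strongly} to $\mathbf{y}$ if
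\begin{align*}
\tr Q(\mathbf{Y}_{N})\to\tau(Q(\mathbf{y}))\qquad\text{and}\qquad\|Q(\mathbf{Y}_{N})\|\to\|Q(\mathbf{y})\|
\end{align*}
for every noncommutative $*$-polynomial $Q$. For random matrices these limits are in probability.

\begin{definition}
An \textbf{i.i.d.\ matrix} is a matrix $X=N^{-1/2}(\xi_{ij})_{i,j=1}^{N}$, where the $\xi_{ij}$ are independent copies of a fixed real or complex random variable $\xi$ with
\begin{align*}
\E\xi=0,\qquad\E|\xi|^{2}=1,\qquad\E|\xi|^{p}<\infty\quad\text{for some }p>4.
\end{align*}
\end{definition}

No density is assumed, so random signs are included. The first theorem identifies the limit of the Schur form.

\begin{theorem}\label{thm1}
Let $X$ be an i.i.d.\ matrix and take any decomposition \eqref{eq:schur} with $|\Lambda_{11}|\leq\cdots\leq|\Lambda_{NN}|$. For every $*$-polynomial $Q$, both $\tr Q(\Lambda,T)$ and $\|Q(\Lambda,T)\|$ converge in probability to constants that do not depend on the law of $\xi$. Moreover, $T$ converges strongly to $\sT$. In particular,
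\begin{align*}
\tr (T^{*}T)^{n}\to\frac{n^{n}}{(n+1)!},\qquad\|T\|\to\sqrt{e}.
\end{align*}
\end{theorem}

The Brown measure of $c$ is $\mu$. For a Borel set $B$, the Haagerup--Schultz projection $q_{B}\in W^{*}(c)$ is the largest $c$-invariant projection on which the Brown measure of $c$ is concentrated on $B$. It increases with $B$, and $\tau(q_{B})=\mu(B)$ \cite[Theorem 1.1]{HS}. Given a continuous function $\phi:\C\to\mathbb{R}$, we set
\begin{align*}
P(t):=P_{\{\phi\leq t\}},\qquad q(t):=q_{\{\phi\leq t\}}.
\end{align*}
We call a level $t$ \emph{regular} if $\mu\{\phi=t\}=0$ and $\phi|_{\D}$ has no local extremum with value $t$.

\begin{theorem}\label{thm2}
Let $X$ be an i.i.d.\ matrix and let $\phi$ be continuous.
\begin{enumerate}[i)]
\item For all $t<t'$ and $\epsilon>0$ there is a $*$-polynomial $Q$, depending only on $\phi,t,t',\epsilon$, such that with high probability
\begin{align*}
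\Bigl\|\int_{t}^{t'}P(u)\dd u-Q(X)\Bigr\|<\epsilon,\qquad\Bigl\|\int_{t}^{t'}q(u)\dd u-Q(c)\Bigr\|<\epsilon.
\end{align*}
\item If $t_{1}<\cdots<t_{m}$ are regular, then $(X,P(t_{1}),\dots,P(t_{m}))$ converges strongly to $(c,q(t_{1}),\dots,q(t_{m}))$.
\end{enumerate}
\end{theorem}

For disks and their complements the limits are explicit. The angle between two subspaces means the smallest angle between non-zero vectors in them.

\begin{corollary}\label{cor}
Let $0<r_{1}<r_{2}<1$, $V_{1}=V_{\{|z|\leq r_{1}\}}$ and $V_{2}=V_{\{|z|\geq r_{2}\}}$. Then, in probability,
\begin{align*}
\|X|_{V_{1}}\|\to2r_{1},\qquad\|(X|_{V_{2}})^{-1}\|\to\frac{1}{1-\sqrt{1-r_{2}^{2}}},\qquad\angle(V_{1},V_{2})\to\arcsin r_{2}-\arcsin r_{1}.
\end{align*}
\end{corollary}

The main difficulty in both theorems is the convergence of norms, which a single exceptional direction could destroy. We exclude such directions with the following bound. It holds for all invariant subspaces at once, including those chosen after looking at $X$.

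\begin{theorem}\label{thm3}
Let $X$ be an i.i.d.\ matrix. There are $C,\gamma>0$ such that, with high probability, the following statements hold for all $\delta\in[N^{-\gamma},1]$.
\begin{enumerate}[i)]
\item For every invariant subspace $V$ of $X$ and every $z$ with $\dist(z,\spec X|_{V})\geq\delta$,
\begin{align}
\|(X|_{V}-z)^{-1}\|\leq C\delta^{-2}.\label{eq:res}
\end{align}
\item For any two non-empty sets $B,B'\subset\spec X$ with $\dist(B,B')\geq\delta$, we have $\angle(V_{B},V_{B'})\geq\delta^{3}/C$.
\end{enumerate}
\end{theorem}

The second limit in Corollary \ref{cor} shows that the power $\delta^{-2}$ is optimal. Our exponent $\gamma$ is small, so the theorem does not reach the scale $N^{-1/2}$ of the eigenvalue spacing.

Section \ref{sec:circular} recalls the triangular model of the circular operator and proves an overlap bound for its approximate eigenvectors. Section \ref{sec:class} isolates two deterministic properties of $X$, which are all that the proofs use. Theorems \ref{thm3}, \ref{thm2} and \ref{thm1} are proved in Sections \ref{sec:thm3}, \ref{sec:thm2} and \ref{sec:thm1} respectively. The appendix checks the two properties for i.i.d.\ matrices.

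\section{The Circular Operator}\label{sec:circular}
Let $\mc{F}=\bigoplus_{k\geq1}L^{2}([0,1]^{k})$. Let $\mc{D}=L^{\infty}[0,1]$ act on $\mc{F}$ by multiplication in the first variable, and define $\ell\psi=1\otimes\psi$. Then
\begin{align}
\ell^{*}a\ell=\int_{0}^{1}a(t)\dd t,\qquad a\in\mc{D}.\label{eq:ell}
\end{align}
Put $s=\ell+\ell^{*}$. The vector state at $1\in L^{2}[0,1]$ is a faithful trace $\tau$ on $W^{*}(\mc{D},s)$, and $s$ is semicircular and free from $\mc{D}$ \cite{Shl}. For a partition $\mc{I}$ of $[0,1]$ into consecutive intervals $I_{1},\dots,I_{n}$, set
\begin{align*}
\sT_{\mc{I}}:=\sum_{i<j}1_{I_{i}}\,s\,1_{I_{j}}.
\end{align*}
The operator $\sT$ is the norm limit of $\sT_{\mc{I}}$ as the mesh tends to zero.

A \emph{chart} is a measurable map $f:[0,1]\to\D$ that sends Lebesgue measure to $\mu$. It is \emph{adapted} to $B$ if $f^{-1}(B)=[0,\mu(B)]$ up to a null set. To obtain a chart adapted to several nested sets, one maps consecutive intervals onto their successive differences. The following facts are proved in \cite[Sections 3--5, 7 and 8]{DH04}; see also \cite[Section 4]{DK2}.

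\begin{proposition}[Dykema--Haagerup]\label{prop:DT}
\leavevmode
\begin{enumerate}[i)]
\item We have $\sT-\sT_{\mc{I}}=\sum_{i}1_{I_{i}}\sT1_{I_{i}}$, and $\|1_{I}\sT1_{I}\|=\sqrt{e|I|}$ for every interval $I$.
\item For every chart $f$, the operator $c=f+\sT$ is circular. If $f$ is adapted to $B$, then $q_{B}=1_{[0,\mu(B)]}$.
\item The compressions of $c$ to $q_{B}$ and $1-q_{B}$ have spectra $\supp(\mu|_{B})$ and $\supp(\mu|_{\C\setminus B})$ respectively.
\item Let $0<r<1$. The restriction of $c$ to $q_{\{|z|\leq r\}}$ is $r$ times a circular operator, and so has norm $2r$. The restriction to $q_{\{|z|\geq r\}}$ is $\sqrt{1-r^{2}}$ times a circular free Poisson operator of parameter $(1-r^{2})^{-1}$, and so its modulus has spectrum $[1-\sqrt{1-r^{2}},1+\sqrt{1-r^{2}}]$.
\end{enumerate}
\end{proposition}

The joint distribution of $c$ and the $q_{B}$ does not depend on the realisation of $c$, so we may change the chart whenever convenient.

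\begin{lemma}\label{lem:cont}
If $t_{1}<\cdots<t_{m}$ are regular, then $(c,q(t_{1}+\epsilon),\dots,q(t_{m}+\epsilon))$ converges strongly to $(c,q(t_{1}),\dots,q(t_{m}))$ as $\epsilon\to0$ from either side.
\end{lemma}
\begin{proof}
Put $t_{0}=-\infty$ and $t_{m+1}=\infty$, and let $\mu_{i}^{\epsilon}$ be the restriction of $\mu$ to $\{t_{i}+\epsilon<\phi\leq t_{i+1}+\epsilon\}$. By regularity, $\mu_{i}^{\epsilon}\to\mu_{i}^{0}$ in total variation and $\supp\mu_{i}^{0}=\D\cap\{t_{i}\leq\phi\leq t_{i+1}\}$. The supports therefore converge in the Hausdorff sense, and if $\mu_{i}^{0}=0$ then $\mu_{i}^{\epsilon}=0$ for small $\epsilon$.

Fix $n$. Divide $[0,1]$ into consecutive intervals of lengths $\mu_{i}^{\epsilon}(\C)$, and cut each of them into $n$ equal parts to obtain a partition $\mc{I}^{\epsilon}$. Choose a chart $f^{\epsilon}$ that sends Lebesgue measure on each part of the $i$-th interval to $\mu_{i}^{\epsilon}/n$. By the previous paragraph, the commuting tuple $(f^{\epsilon},(1_{I})_{I\in\mc{I}^{\epsilon}})$ converges strongly to the corresponding tuple with $\epsilon=0$.

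Strong convergence is preserved when a free semicircular element is adjoined; see Shlyakhtenko's appendix to \cite{Male}, or \cite{Sko}. The lemma therefore holds with $f^{\epsilon}+\sT_{\mc{I}^{\epsilon}}$ in place of $c=f^{\epsilon}+\sT$. These two operators differ by at most $\sqrt{e/n}$, and $n$ is arbitrary.
\end{proof}

The next lemma says that approximate eigenvectors of $c$ at two different points cannot be close to each other. Its first step resembles the inequality $\|(h-z)^{*}v\|\leq\|(h-z)v\|$ for hyponormal operators $h$, which underlies their local spectral theory \cite{Put}.

\begin{lemma}\label{lem:two}
Let $0<|z-\zeta|\leq1$ and $\sigma=|z-\zeta|^{2}/400$. For all vectors $v,w$,
\begin{align}
\|(c-z)v\|^{2}+\|(c-\zeta)w\|^{2}+\sigma^{2}\|v-w\|^{2}\geq\frac{\sigma^{2}}{2}\bigl(\|v\|^{2}+\|w\|^{2}\bigr).\label{eq:two}
\end{align}
\end{lemma}
\begin{proof}
The claim is the positivity of a $2\times2$ matrix over $C^{*}(c)$. We may therefore use Voiculescu's realisation $c=\ell_{1}+\ell_{2}^{*}$, where $\ell_{1},\ell_{2}$ are creation operators on a full Fock space with $\ell_{i}^{*}\ell_{j}=\delta_{ij}$ \cite{VDN}. Let $\Pi$ be the projection $1-\ell_{1}\ell_{1}^{*}-\ell_{2}\ell_{2}^{*}$. Normalise so that $\|v\|^{2}+\|w\|^{2}=1$. We may assume that $\|(c-z)v\|\leq\sigma$ and $\|(c-\zeta)w\|\leq\sigma$, since otherwise there is nothing to prove. Then
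\begin{align*}
\bigl|\langle(z-\ell_{1})v,(\zeta-\ell_{1})w\rangle-\langle\ell_{2}^{*}v,\ell_{2}^{*}w\rangle\bigr|\leq3\sigma.
\end{align*}
Expanding, and using $\ell_{1}^{*}\ell_{1}=1$ and $\ell_{2}\ell_{2}^{*}=1-\ell_{1}\ell_{1}^{*}-\Pi$, we rewrite this as
\begin{align}
\bigl|\langle(\ell_{1}^{*}-\bar\zeta)v,(\ell_{1}^{*}-\bar z)w\rangle+\langle\Pi v,\Pi w\rangle\bigr|\leq3\sigma.\label{eq:fock}
\end{align}
Set $g=(\ell_{1}^{*}-\bar z)v$ and $h=(\ell_{1}^{*}-\bar\zeta)w$. The same computation, with both pairs equal to $(v,z)$ or both equal to $(w,\zeta)$, gives
\begin{align*}
\|g\|^{2}+\|\Pi v\|^{2}\leq3\sigma,\qquad\|h\|^{2}+\|\Pi w\|^{2}\leq3\sigma.
\end{align*}
With $\Delta=z-\zeta$, the first inner product in \eqref{eq:fock} equals $\langle g+\bar\Delta v,h-\bar\Delta w\rangle$. Hence
\begin{align*}
|\Delta|^{2}|\langle v,w\rangle|\leq6\sigma+2|\Delta|\sqrt{3\sigma}\leq|\Delta|^{2}/4.
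\end{align*}
It follows that $\|v-w\|^{2}\geq1/2$, which proves \eqref{eq:two}.
\end{proof}

\section{A Deterministic Class of Matrices}\label{sec:class}
\begin{definition}
Let $a\in(0,1)$ and $b>0$. An $N\times N$ matrix $X$ belongs to $\mc{E}_{N}(a,b)$ if it has the following two properties. First, for all $k\leq N^{a}$ and all $k\times k$ matrices $A_{0}=A_{0}^{*}$ and $A_{1}$ of norm at most one,
\begin{equation}\tag{A1}\label{A1}
\spec(A_{0}\otimes1+A_{1}\otimes X+A_{1}^{*}\otimes X^{*})\subset\spec(A_{0}\otimes1+A_{1}\otimes c+A_{1}^{*}\otimes c^{*})+[-N^{-a},N^{-a}].
\end{equation}
Second,
\begin{equation}\tag{A2}\label{A2}
\|(X-z)^{-1}\|\leq N^{b}\qquad\text{whenever }\dist(z,\spec X)\geq N^{-2}.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:iid}
For every i.i.d.\ matrix there are $a,b$ such that $X\in\mc{E}_{N}(a,b)$ with high probability.
\end{proposition}

This is proved in Appendix \ref{app}. It reduces all our results to the corresponding statements for an arbitrary deterministic sequence $X=X_{N}\in\mc{E}_{N}(a,b)$. We fix such a sequence until the end of Section \ref{sec:thm1}, and always take $N$ large. By \eqref{A1} with $k=2$ we have $\|X\|\leq3$. Since $c^{*}$ is circular, $X^{*}$ also belongs to $\mc{E}_{N}(a,b)$.

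A \emph{pencil} is an expression $L(y)=L_{0}\otimes1+L_{1}\otimes y+L_{2}\otimes y^{*}$ whose coefficients are scalar matrices, possibly rectangular. Condition \eqref{A1} allows us to move quadratic inequalities from $c$ to $X$.

\begin{lemma}\label{lem:transfer}
Let $A$ be a self-adjoint $k\times k$ pencil and $L$ an $l\times k$ pencil. Suppose that $k+l\leq N^{a}$ and that all coefficients have norm at most $M$, where $M\geq1$. If $A(c)+L(c)^{*}L(c)\geq0$, then
\begin{align*}
A(X)+L(X)^{*}L(X)\geq-CM^{3}N^{-a}
\end{align*}
with an absolute constant $C$.
\end{lemma}
\begin{proof}
Let $-\lambda<0$ be an eigenvalue of $A(X)+L(X)^{*}L(X)$. Then $\lambda\leq\|A(X)\|\leq7M$. The self-adjoint pencil
\begin{align*}
H(y)=\begin{pmatrix}-1&L(y)\\L(y)^{*}&A(y)+\lambda\end{pmatrix}
\end{align*}
has coefficients of norm at most $CM$, and the Schur complement of its upper left block is $A(y)+\lambda+L(y)^{*}L(y)$. Thus $H(X)$ is singular, and \eqref{A1} gives $\dist(0,\spec H(c))\leq CMN^{-a}$. On the other hand, the Schur complement at $c$ is at least $\lambda$, so
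\begin{align*}
\|H(c)^{-1}\|\leq1+\frac{1+\|L(c)\|^{2}}{\lambda}\leq\frac{CM^{2}}{\lambda}.
\end{align*}
Comparing the two estimates gives $\lambda\leq CM^{3}N^{-a}$.
\end{proof}

For a free ultrafilter $\omega$ on $\mathbb{N}$, let $\mc{Q}$ be the C$^{*}$-algebra of bounded sequences of $N\times N$ matrices modulo those with $\lim_{\omega}\|Y_{N}\|=0$. It has the norm $\lim_{\omega}\|Y_{N}\|$ and the non-faithful trace $\tau_{\omega}=\lim_{\omega}\tr$. Let $x\in\mc{Q}$ be the class of $(X_{N})$.

By \eqref{A1}, the spectrum of every self-adjoint pencil at $x$ is contained in its spectrum at $c$. The linearisation theorem \cite[Theorem 2.2]{HT} states that $c\mapsto x$ then extends to a unital $*$-homomorphism. The algebra $C^{*}(c)$ is simple and has a unique trace \cite{Dyk}, so this homomorphism is isometric and preserves the trace. We may thus identify
\begin{align}
(C^{*}(x),\tau_{\omega})=(C^{*}(c),\tau).\label{eq:ident}
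\end{align}
Since $\omega$ is arbitrary, $\|X^{k}\|\to\|c^{k}\|$ for every $k$. As $\spec c=\D$, the spectral radius of $X$ is at most $1+o(1)$.

\section{Proof of Theorem \ref{thm3}}\label{sec:thm3}
If the resolvent of a restriction is large and varies slowly, it produces nearly equal approximate eigenvectors at two different points, contradicting Lemma \ref{lem:two}. We find a point of slow variation by the classical device of maximising a weighted norm.

By Lemmas \ref{lem:two} and \ref{lem:transfer}, for $|z|,|\zeta|\leq5$ with $0<|z-\zeta|\leq1$ and $\sigma=|z-\zeta|^{2}/400$,
\begin{align}
\|(X-z)v\|^{2}+\|(X-\zeta)w\|^{2}+\sigma^{2}\|v-w\|^{2}\geq\Bigl(\frac{\sigma^{2}}{2}-CN^{-a}\Bigr)\bigl(\|v\|^{2}+\|w\|^{2}\bigr).\label{eq:twoN}
\end{align}
Let $V\neq\{0\}$ be invariant, and write $R(z)=(X|_{V}-z)^{-1}$ and $d(z)=\dist(z,\spec X|_{V})$. We first show that
\begin{align}
\|R(z)\|\leq N^{b}\qquad\text{if }d(z)\geq4/N.\label{eq:apriori}
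\end{align}
The radii of circles about $z$ that pass within $N^{-2}$ of $\spec X$ form a set of measure at most $2/N$. Hence \eqref{A2} applies on some circle about $z$ of radius at most $3/N$. On that circle $R$ is a restriction of the resolvent of $X$, and $R$ is holomorphic inside it. The maximum principle gives \eqref{eq:apriori}.

Set $\delta_{0}=N^{-a/9}$ and $m=\lceil9b/a\rceil$, and define
\begin{align*}
\psi(t)=\min(t,1)^{2}\min(t/\delta_{0},1)^{m},\qquad M=\max_{d(z)\geq4/N}\psi(d(z))\|R(z)\|.
\end{align*}
The maximum is attained because $R$ vanishes at infinity. We claim that $M$ is bounded by a constant depending only on $m$. Suppose that $M>1$, and let $z$ be a maximiser. Then $|z|\leq4$, since $\|X\|\leq3$. Also $d(z)>\delta_{0}^{2}$, by \eqref{eq:apriori} and the bound $\psi(\delta_{0}^{2})\leq N^{-b}$.

Put $\rho=\min(d(z),1)$. For $|\zeta-z|\leq\rho/2$ we have $d(\zeta)\geq d(z)/2\geq4/N$. Since $\psi$ is non-decreasing and $\psi(t)\leq2^{m+2}\psi(t/2)$, maximality gives
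\begin{align*}
\|R(\zeta)\|\leq2^{m+2}\|R(z)\|,\qquad|\zeta-z|\leq\rho/2.
\end{align*}
Now fix $\zeta$ with $|\zeta-z|=2^{-m-6}\rho$. The Schwarz lemma yields $\|R(\zeta)-R(z)\|\leq\|R(z)\|/4$. Choose $u\in V$ with $\|u\|=\|R(z)\|^{-1}$ such that $v=R(z)u$ is a unit vector, and let $w=R(\zeta)u$. Then
\begin{align*}
(X-z)v=(X-\zeta)w=u,\qquad\|v-w\|\leq1/4.
\end{align*}
Since $\rho\geq\delta_{0}^{2}$, we have $\sigma^{2}\geq N^{-8a/9}/C$, so the factor on the right of \eqref{eq:twoN} is at least $\sigma^{2}/4$. Thus $2\|u\|^{2}+\sigma^{2}/16\geq\sigma^{2}/4$, whence $\|u\|\geq\sigma/4$ and
\begin{align*}
M\leq\rho^{2}\|R(z)\|\leq4\rho^{2}/\sigma=1600\cdot4^{m+6}.
\end{align*}
This proves the claim, and with it \eqref{eq:res} for all $\delta\in[\delta_{0},1]$.

For part ii), take $\gamma=a/10$ and $V=V_{B}+V_{B'}$. Let $\chi$ be a $(4/\delta)$-Lipschitz function equal to one within distance $\delta/4$ of $B$ and to zero beyond distance $\delta/2$. By the Cauchy--Pompeiu formula, the idempotent on $V$ with range $V_{B}$ and kernel $V_{B'}$ is
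\begin{align*}
\frac{1}{\pi}\int_{\C}\bar\partial\chi(z)\,(X|_{V}-z)^{-1}\dd^{2}z.
\end{align*}
The integrand is supported in $\{|z|\leq4\}$, at distance at least $\delta/4\geq\delta_{0}$ from $B\cup B'$. By part i) the idempotent has norm at most $C\delta^{-3}$. This norm equals $1/\sin\angle(V_{B},V_{B'})$, which completes the proof.\qed

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}
Identifying an ultralimit of spectral projections through a uniqueness property is an idea from \cite{Haa,HS}, where it is used in a tracial ultraproduct. Theorem \ref{thm3} makes it available in $\mc{Q}$, where no directions are discarded.

\subsection{Averaged Projections}
We say that a projection $p$ \emph{splits $y$ at level $t$} if $(1-p)yp=0$ and the compressions of $y$ to $p$ and $1-p$ have spectra in $\D\cap\{\phi\leq t\}$ and $\D\cap\{\phi\geq t\}$ respectively. This property is preserved by unital $*$-homomorphisms.

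By Proposition \ref{prop:DT}, $q(t)$ splits $c$ at level $t$. Let $p(t)\in\mc{Q}$ be the class of $P(t)$. Apply Theorem \ref{thm3} to $X$ on the range of $P(t)$ and to $X^{*}$ on its orthogonal complement. Since the spectral radius of $X$ is at most $1+o(1)$, we find that $p(t)$ splits $x$ at level $t$.

\begin{lemma}\label{lem:nest}
If $p$ and $p'$ split $y$ at levels $t<t'$, then $p\leq p'$.
\end{lemma}
\begin{proof}
The operator $S=(1-p')p$ satisfies $(1-p')y(1-p')S=Spyp$. The two compressions have disjoint spectra, so $S=0$ by the Sylvester--Rosenblum theorem.
\end{proof}

The Riemann sums of an increasing family of projections converge in norm, with error at most the mesh. Let $p(u)$ and $p'(u)$ be two families that split the same operator at each level $u$. Lemma \ref{lem:nest} gives $p(u)\leq p'(u+\epsilon)$ and $p'(u)\leq p(u+\epsilon)$ for all $\epsilon>0$. Therefore
\begin{align}
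\int_{t}^{t'}p(u)\dd u=\int_{t}^{t'}p'(u)\dd u.\label{eq:unique}
\end{align}

\begin{proof}[Proof of part i)]
Put $\bar p=\int_{t}^{t'}p(u)\dd u$, which is the class of $\int_{t}^{t'}P(u)\dd u$. Consider $\mc{Q}$ in its universal representation. If a unitary $W$ commutes with $x$, then $Wp(u)W^{*}$ splits $x$ at level $u$, so $W\bar pW^{*}=\bar p$ by \eqref{eq:unique}. Hence $\bar p$ lies in the bicommutant of $C^{*}(x)$, which is its ultraweak closure. In this representation every bounded functional on $\mc{Q}$ is ultraweakly continuous, so the Hahn--Banach theorem gives $\bar p\in C^{*}(x)$.

Two C$^{*}$-algebras embed in their full free product with amalgamation over a common subalgebra \cite[Theorem 3.1]{Bla}. By \eqref{eq:ident}, we can therefore represent $\mc{Q}$ and $B(\mc{F})$ faithfully and unitally on one Hilbert space $\mc{H}$ in such a way that $x=c$. On $\mc{H}$, \eqref{eq:unique} gives
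\begin{align}
\int_{t}^{t'}p(u)\dd u=\int_{t}^{t'}q(u)\dd u\in C^{*}(c).\label{eq:avg}
\end{align}
Choose $Q$ with $\|\int_{t}^{t'}q(u)\dd u-Q(c)\|<\epsilon$. This choice depends neither on the sequence $(X_{N})$ nor on $\omega$. By \eqref{eq:avg}, the norm just written equals $\lim_{\omega}\|\int_{t}^{t'}P(u)\dd u-Q(X)\|$ for every $\omega$.
\end{proof}

We record a consequence for later use. Take $\phi(z)=|z|$ and $0<\delta\leq1$, and let $c_{t}$ and $c^{t}$ be the compressions of $c$ to $q(t)$ and $1-q(t)$. Then
\begin{align}
\|(c_{t}-z)^{-1}\|\leq C\delta^{-2}\quad(|z|\geq t+\delta),\qquad\|(c^{t}-z)^{-1}\|\leq C\delta^{-2}\quad(|z|\leq t-\delta).\label{eq:resc}
\end{align}
Indeed, the inverses exist by Proposition \ref{prop:DT}. On $\mc{H}$ we have $p(t-\delta/2)\leq q(t)\leq p(t+\delta/2)$. Theorem \ref{thm3} therefore bounds $c-z$ from below on $q(t)\mc{H}$ in the first case, and $(c-z)^{*}$ from below on $(1-q(t))\mc{H}$ in the second.

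\subsection{Removing the Average}
\begin{proof}[Proof of part ii)]
Realise $c=f+\sT$ with a chart adapted to $\{\phi\leq t\}$ for all $t$ of the form $t_{j}$ or $t_{j}\pm1/n$. This is possible because these levels accumulate only at the $t_{j}$, whose level sets are null. We continue to work on $\mc{H}$, and write $\mathbf{p}=(p(t_{j}))_{j}$ and $\mathbf{q}=(q(t_{j}))_{j}$.

\emph{Step 1: traces.} Let $a_{j}^{-}$ and $a_{j}^{+}$ be the averages of $p(u)$ over $[t_{j}-\epsilon,t_{j}]$ and $[t_{j},t_{j}+\epsilon]$. By \eqref{eq:avg} they belong to $C^{*}(c)$, and both $p(t_{j})$ and $q(t_{j})$ lie between them. Hence $\tau_{\omega}((a_{j}^{+}-p(t_{j}))^{2})$ and $\tau((a_{j}^{+}-q(t_{j}))^{2})$ are at most
\begin{align*}
\tau(a_{j}^{+}-a_{j}^{-})\leq\mu\{|\phi-t_{j}|\leq\epsilon\},
\end{align*}
which tends to zero with $\epsilon$. It follows that $\tau_{\omega}(Q(x,\mathbf{p}))=\tau(Q(c,\mathbf{q}))$ for every $Q$. Since $\tau$ is faithful, taking high moments gives $\|Q(c,\mathbf{q})\|\leq\|Q(x,\mathbf{p})\|$. It remains to prove the opposite inequality.

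\emph{Step 2: the boundary layers.} Define, in the strong operator topology of $B(\mc{H})$,
\begin{align*}
q_{j}^{\pm}=\lim_{n\to\infty}q(t_{j}\pm1/n).
\end{align*}
These projections are $c$-invariant and commute with $\mc{D}$. They may differ from $q(t_{j})$, because the representation of $B(\mc{F})$ on $\mc{H}$ need not be normal. By Lemma \ref{lem:nest}, $q_{j}^{-}\leq p(t_{j})\leq q_{j}^{+}$. Put
\begin{align*}
E_{j}=q_{j}^{+}-q_{j}^{-},\qquad F_{j}=p(t_{j})-q_{j}^{-}\leq E_{j}.
\end{align*}
The $E_{j}$ are mutually orthogonal. By \eqref{eq:ell}, $\ell^{*}E_{j}\ell\leq\mu\{|\phi-t_{j}|\leq1/n\}$ for every $n$, so
\begin{align}
E_{j}\ell=0.\label{eq:kill}
\end{align}
In particular $E_{j}sE_{j}=0$, and hence $E_{j}\sT E_{j}=0$. The compression of $c$ to $E_{j}\mc{H}$ is therefore the normal operator $\nu=fE_{j}$. Its spectrum lies in the compact null set $K=\D\cap\{\phi=t_{j}\}$.

We claim that $F_{j}$ commutes with $f$. The space $F_{j}\mc{H}$ is $\nu$-invariant because $p(t_{j})$ is $c$-invariant. We check that it is also invariant under $(\nu-z)^{-1}$ for every $z\notin K$. There are two cases.
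\begin{itemize}
\item Suppose that $z\notin\D\cap\{\phi\leq t_{j}\}$. Then $c-z$ maps $p(t_{j})\mc{H}$ onto itself. Passing to the quotient by the invariant subspace $q_{j}^{-}\mc{H}$, we see that $\nu-z$ maps $F_{j}\mc{H}$ onto itself.
\item Suppose that $z\notin\D\cap\{\phi\geq t_{j}\}$. Then the compression of $c-z$ to $1-p(t_{j})$ is injective. So is its restriction to the invariant subspace $(E_{j}-F_{j})\mc{H}$, which is the compression of $\nu-z$ to that subspace. Thus $v\in E_{j}\mc{H}$ and $(\nu-z)v\in F_{j}\mc{H}$ imply $v\in F_{j}\mc{H}$.
\end{itemize}
By the Hartogs--Rosenthal theorem, rational functions with poles off $K$ are uniformly dense in $C(K)$. Hence $F_{j}\mc{H}$ is invariant under $\nu^{*}$, which proves the claim.

\emph{Step 3: reduction to $q_{j}^{\pm}$.} Let $E=\sum_{j}E_{j}$ and $F=\sum_{j}F_{j}$. Let $\mc{D}_{0}$ be the commutative unital $*$-algebra generated by $f$, the $q_{j}^{\pm}$, and the $1_{[0,t]}$ with $t$ different from all $\tau(q(t_{j}))$. For each $j$, every one of these projections lies below $q_{j}^{-}$ or above $q_{j}^{+}$. Together with Step 2, this shows that $\mc{D}_{0}$ commutes with $E$ and $F$. By \eqref{eq:kill} we have $q_{j}^{\pm}\ell=q(t_{j})\ell$, so $\ell^{*}a\ell$ is a scalar for every $a\in\mc{D}_{0}$.

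Let $\mc{A}$ be the $*$-algebra generated by $\mc{D}_{0}$ and $\ell$. By the last observation, it is spanned by words in which every $\ell$ stands to the left of every $\ell^{*}$. If such a word $w$ contains an $\ell$, then $Ew=0$ by \eqref{eq:kill}. If it contains an $\ell^{*}$, then $wF=0$. Otherwise $w\in\mc{D}_{0}$. In all cases
\begin{align*}
(E-F)wF=0.
\end{align*}
Let $Z$ be the projection onto the closed span of $\mc{A}F\mc{H}$. Then $Z$ commutes with $\mc{A}$, and $ZE=F$. The norm closure of $\mc{A}$ contains $c$, so $Z$ commutes with $c$ as well. Moreover,
\begin{align*}
p(t_{j})=q_{j}^{-}+ZE_{j}=Zq_{j}^{+}+(1-Z)q_{j}^{-}.
\end{align*}
Writing $\mathbf{q}^{\pm}=(q_{j}^{\pm})_{j}$, we obtain $Q(x,\mathbf{p})=ZQ(c,\mathbf{q}^{+})+(1-Z)Q(c,\mathbf{q}^{-})$. The norm is lower semicontinuous in the strong operator topology, so Lemma \ref{lem:cont} gives
\begin{align*}
\|Q(x,\mathbf{p})\|\leq\max_{\pm}\|Q(c,\mathbf{q}^{\pm})\|\leq\max_{\pm}\liminf_{n\to\infty}\bigl\|Q\bigl(c,(q(t_{j}\pm1/n))_{j}\bigr)\bigr\|=\|Q(c,\mathbf{q})\|.
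\end{align*}
Traces and norms thus have the asserted limits along every free ultrafilter, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first two limits follow from Theorem \ref{thm2} ii), with $\phi=|z|$ and $\phi=-|z|$, and from Proposition \ref{prop:DT} iv). For the second one we use $\|(X|_{V_{2}})^{-1}\|^{-2}=9-\|P(9-X^{*}X)P\|$, where $P$ projects onto $V_{2}$.

For the angle, we first show that $q_{\{|z|\leq r_{1}\}}$ and $q_{\{|z|\geq r_{2}\}}$ are free. Realise $c=uc_{0}$, where $c_{0}$ is circular and $u$ is a Haar unitary free from it. The elements $c_{j}=u^{-j}c_{0}u^{j}$, $j\in\mathbb{Z}$, are $*$-free, and
\begin{align*}
c^{k}=u^{k}c_{k-1}\cdots c_{0}=c_{-1}\cdots c_{-k}u^{k}.
\end{align*}
By \cite[Section 8]{HS}, our two projections are spectral projections of the strong operator limits of $(c^{*k}c^{k})^{1/2k}$ and $(c^{k}c^{*k})^{1/2k}$ respectively. They therefore belong to the free algebras $W^{*}(c_{j}:j\geq0)$ and $W^{*}(c_{j}:j<0)$.

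The product of two free projections with positive traces $\alpha,\beta$, where $\alpha+\beta<1$, has norm $\sqrt{\alpha(1-\beta)}+\sqrt{\beta(1-\alpha)}$ \cite{VDN}. Taking $\alpha=r_{1}^{2}$ and $\beta=1-r_{2}^{2}$, we find
\begin{align*}
g(r_{1},r_{2}):=\|q_{\{|z|\leq r_{1}\}}q_{\{|z|\geq r_{2}\}}\|=\cos(\arcsin r_{2}-\arcsin r_{1}).
\end{align*}
The cosine of $\angle(V_{1},V_{2})$ is $\|P_{\{|z|\leq r_{1}\}}P_{\{|z|\geq r_{2}\}}\|$. This norm can only increase if each projection is replaced by its average over the next $\epsilon$ of levels, and can only decrease if we average over the preceding $\epsilon$. By Theorem \ref{thm2} i) and \eqref{eq:ident}, its limit points lie between $g(r_{1}-\epsilon,r_{2}+\epsilon)$ and $g(r_{1}+\epsilon,r_{2}-\epsilon)$. Now let $\epsilon\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}
In this section $\phi(z)=|z|$. Theorem \ref{thm2} describes the blocks of $T$ that join different annuli of fixed width. We must show that the part of $T$ inside a thin annulus is small. Since triangular truncation can cost a factor $\log N$, we need an estimate for annuli whose width shrinks with $N$.

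\begin{lemma}\label{lem:thin}
For every $r_{0}\in(0,1)$ there are $C,\delta_{1}>0$ such that the following holds for large $N$. If $r\in[r_{0},2]$ and $\delta\in[(\log N)^{-4},\delta_{1}]$, then the compression $Y$ of $X$ to the range of $P(r+\delta)-P(r)$ satisfies
\begin{align*}
\|Y-r^{2}(Y^{*})^{-1}\|\leq C\sqrt{\delta}.
\end{align*}
\end{lemma}
\begin{proof}
We express membership of the annular layer through finitely many linear equations, prove the resulting quadratic inequality for $c$, and then apply Lemma \ref{lem:transfer}. Constants may depend on $r_{0}$.

Let $K=\lceil\delta^{-2}\rceil$, $\alpha=r+3\delta$ and $\beta=r-2\delta$. For a tuple of vectors $\mathbf{u}=(v_{0},\dots,v_{K},w_{1},\dots,w_{K})$, put $w_{0}=v_{0}$. Let $L(y)\mathbf{u}$ be the tuple with components
\begin{align*}
yv_{j}-\alpha v_{j+1},\quad y^{*}w_{j+1}-\beta w_{j}\quad(0\leq j<K),\qquad v_{K},\qquad w_{K},
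\end{align*}
and define $\Phi_{y}(\mathbf{u})=\langle yv_{0}-r^{2}\beta^{-1}w_{1},v_{0}\rangle$.

\emph{The inequality for $c$.} Write $\eta=\|L(c)\mathbf{u}\|$, $q_{+}=q(r+4\delta)$, $q_{-}=q(r-3\delta)$ and $G=q_{+}-q_{-}$. Let $c_{+}$ and $c_{-}$ be the compressions of $c$ to $1-q_{+}$ and $q_{-}$. Cauchy's formula on the circles of radii $\alpha$ and $\beta$, together with \eqref{eq:resc}, gives
\begin{align}
\|(\alpha c_{+}^{-1})^{j}\|+\|(c_{-}/\beta)^{j}\|\leq C\delta^{-2},\qquad j\geq0.\label{eq:powers}
\end{align}
Let $g_{j}=cv_{j}-\alpha v_{j+1}$ and $h_{j}=c^{*}w_{j+1}-\beta w_{j}$. Since $q_{\pm}$ are invariant,
\begin{align*}
(1-q_{+})v_{j}&=\alpha c_{+}^{-1}(1-q_{+})(v_{j+1}+\alpha^{-1}g_{j}),\\
q_{-}w_{j}&=(c_{-}^{*}/\beta)\,q_{-}w_{j+1}-\beta^{-1}q_{-}h_{j}.
\end{align*}
Iterating up to $j=K$, and using \eqref{eq:powers} and the Cauchy--Schwarz inequality, we obtain
\begin{align}
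\|(1-q_{+})v_{0}\|+\|q_{-}v_{0}\|+\|q_{-}w_{1}\|\leq C\delta^{-3}\eta.\label{eq:leak}
\end{align}

Let $c_{G}$ be the compression of $c$ to $G$. In an adapted chart, $G$ is the indicator of an interval of length at most $C\delta$, on which $|f|=r+O(\delta)$. By Proposition \ref{prop:DT}, $\|c_{G}-fG\|\leq C\sqrt{\delta}$. If $\delta_{1}$ is small, it follows that
\begin{align*}
\|c_{G}^{-1}\|\leq C,\qquad\|c_{G}-r^{2}(c_{G}^{*})^{-1}\|\leq C\sqrt{\delta}.
\end{align*}
Apply $G$ to the equation $c^{*}w_{1}=\beta v_{0}+h_{0}$. Since $Gc^{*}(1-q_{+})=0$, \eqref{eq:leak} gives
\begin{align*}
\|Gw_{1}-\beta(c_{G}^{*})^{-1}Gv_{0}\|\leq C\delta^{-3}\eta.
\end{align*}
By \eqref{eq:leak} again, replacing $v_{0}$ by $Gv_{0}$ changes $\Phi_{c}(\mathbf{u})$ by at most $C\delta^{-3}\eta\|\mathbf{u}\|$. Altogether,
\begin{align*}
|\Phi_{c}(\mathbf{u})|&\leq C\sqrt{\delta}\|v_{0}\|^{2}+C\delta^{-3}\eta\|\mathbf{u}\|\\
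&\leq C\sqrt{\delta}\|v_{0}\|^{2}+\delta^{6}\|\mathbf{u}\|^{2}+C\delta^{-12}\|L(c)\mathbf{u}\|^{2}.
\end{align*}

\emph{The inequality for $X$.} For each $|\theta|=1$, the resulting bound on $\operatorname{Re}(\theta\Phi_{c})$ has the form required by Lemma \ref{lem:transfer}, with pencils of size $O(\delta^{-2})$ and $M=C\delta^{-6}$. Since $\delta\geq(\log N)^{-4}$, the size is less than $N^{a}$ and the error $C\delta^{-18}N^{-a}$ is less than $\delta^{6}$. Therefore
\begin{align}
|\Phi_{X}(\mathbf{u})|\leq C\sqrt{\delta}\|v_{0}\|^{2}+2\delta^{6}\|\mathbf{u}\|^{2}+C\delta^{-12}\|L(X)\mathbf{u}\|^{2}.\label{eq:Phi}
\end{align}

Let $v$ be a unit vector in the range of $P(r+\delta)-P(r)$. Let $W$ be the range of $1-P(r)$, which is $X^{*}$-invariant, and choose
\begin{align*}
v_{j}=\alpha^{-j}X^{j}v,\qquad w_{j}=\beta^{j}(X^{*}|_{W})^{-j}v.
\end{align*}
Theorem \ref{thm3} and Cauchy's formula on the circles of radii $r+2\delta$ and $r-\delta$ give $\|v_{j}\|+\|w_{j}\|\leq C\delta^{-2}e^{-j\delta/3}$. Hence $\|\mathbf{u}\|^{2}\leq C\delta^{-5}$. The only non-zero components of $L(X)\mathbf{u}$ are $v_{K}$ and $w_{K}$, so $\|L(X)\mathbf{u}\|\leq C\delta^{-2}e^{-1/(3\delta)}$. Finally, $Y^{*}$ is a diagonal block of the block triangular matrix $X^{*}|_{W}$, so
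\begin{align*}
\Phi_{X}(\mathbf{u})=\langle(Y-r^{2}(Y^{*})^{-1})v,v\rangle.
\end{align*}
By \eqref{eq:Phi}, the numerical radius of $Y-r^{2}(Y^{*})^{-1}$ is at most $C\sqrt{\delta}$. The norm is at most twice the numerical radius.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We work in the Schur basis, in which $X=\Lambda+T$ and each $P(t)$ projects onto an initial set of coordinates. In Lemma \ref{lem:thin}, the matrix $Y$ is then upper triangular and $(Y^{*})^{-1}$ is lower triangular. The corresponding diagonal block of $T$ is therefore the strictly upper triangular part of $Y-r^{2}(Y^{*})^{-1}$, a matrix of norm at most $C\sqrt{\delta}$.

Fix $r_{0}$, and consider an annulus of fixed width $\delta\leq\delta_{1}$ with radii in $[r_{0},2]$. Bisect it repeatedly until the width lies in $[(\log N)^{-4},2(\log N)^{-4})$. When an annulus of width $\delta'$ is bisected, the rectangular block of $T$ joining its two halves has norm at most $C\sqrt{\delta'}$. Blocks from the same generation occupy disjoint rows and disjoint columns, so their sum obeys the same bound. All generations together contribute at most $C\sqrt{\delta}$.

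What remains is block diagonal. Taking the strictly upper triangular part of a matrix of size at most $N$ increases its norm by a factor of at most $\lceil\log_{2}N\rceil$, as one sees by bisecting the index set. The remainder therefore has norm at most $C(\log N)^{-2}\log N$. Thus the diagonal block of $T$ belonging to the annulus has norm at most $C\sqrt{\delta}+o(1)$.

Now take $\delta=(1-r_{0})/n\leq\delta_{1}/2$ and the regular levels $t_{i}=r_{0}+i\delta$, $0\leq i<n$. Put
\begin{align*}
E_{0}=P(t_{0}),\qquad E_{i}=P(t_{i})-P(t_{i-1})\quad(0<i<n),\qquad E_{n}=1-P(t_{n-1}),
\end{align*}
and let $T'=\sum_{i<j}E_{i}XE_{j}$, so that $T-T'=\sum_{i}E_{i}TE_{i}$. For large $N$, the eigenvalues belonging to $E_{n}$ lie in $\{1-\delta<|z|\leq1+\delta\}$, so the bound above applies to every $i\geq1$. By Corollary \ref{cor}, $\|E_{0}TE_{0}\|\leq\|XE_{0}\|+r_{0}\to3r_{0}$. Hence
\begin{align}
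\limsup_{N\to\infty}\|T-T'\|\leq\max\bigl(3r_{0},\,C(r_{0})\sqrt{\delta}\bigr).\label{eq:TT}
\end{align}

By Theorem \ref{thm2} and Proposition \ref{prop:DT}, the pair $(X,T')$ converges strongly to $(c,\sT_{\mc{I}})$. Here $c$ is realised in an adapted chart, and $\mc{I}$ is the partition with division points $t_{i}^{2}$. Its mesh is at most $\max(r_{0}^{2},2\delta)$. By choosing first $r_{0}$ small and then $n$ large, we make both \eqref{eq:TT} and $\|\sT-\sT_{\mc{I}}\|$ arbitrarily small. It follows that $T$ converges strongly to $\sT$.

In the same way, $(\Lambda,T)=(X-T,T)$ is approximated arbitrarily well in norm by the pairs $(X-T',T')$. Each of these has a strong limit that does not depend on the sequence $(X_{N})$. Consequently $\tr Q(\Lambda,T)$ and $\|Q(\Lambda,T)\|$ converge for every $Q$, and their limits do not depend on the sequence either.
\end{proof}

\appendix
\section{Verification of (A1) and (A2): Proof of Proposition \ref{prop:iid}}\label{app}
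We use two published estimates. The first combines \cite[Theorem 2.6]{BvH} with \cite[Theorem 2.10]{BBvH}.

\begin{proposition}\label{prop:BvH}
Let $H=H_{0}+\sum_{i}Z_{i}$ be a self-adjoint $d\times d$ matrix, where $H_{0}$ is deterministic and the $Z_{i}$ are independent, centred and self-adjoint with $\|Z_{i}\|\leq R$. Put $\sigma^{2}=\|\sum_{i}\E Z_{i}^{2}\|$, and let $v^{2}$ be the norm of the covariance matrix of the entries of $H$. Let $H_{\mathrm{free}}$ be the matrix with jointly semicircular entries that has the same mean and covariance as $H$. For $t\geq0$, with probability at least $1-2de^{-t}$, every point of $\spec H$ lies within
\begin{align*}
C\bigl((v\sigma)^{1/2}(\log d)^{3/4}+vt^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt\bigr)
\end{align*}
of $\spec H_{\mathrm{free}}$, where $C$ is an absolute constant.
\end{proposition}

The second is a special case of the least singular value bound in \cite[Theorem 2.1]{TV08}.

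\begin{proposition}\label{prop:TV}
For an i.i.d.\ matrix $X$ there are $B,C>0$ such that $\mathbb{P}(\|(X-z)^{-1}\|>N^{B})\leq CN^{-7}$ for all $|z|\leq5$.
\end{proposition}

\begin{proof}[Proof of \eqref{A1}]
Fix $0<\kappa<\min(1/4,1/2-2/p)$ and put $a=\kappa/10$. With high probability, all the $|\xi_{ij}|$ are at most $N^{1/2-\kappa}$. Truncating $\xi$ at this level changes its mean by $O(N^{-3/4})$ and its variance by $O(N^{-1/2})$. Let $\widetilde X$ be the matrix formed from the truncated variables after centring and normalising them. Then, with high probability,
\begin{align}
\|X-\widetilde X\|\leq CN^{-1/4}(1+\|\widetilde X\|).\label{eq:trunc}
\end{align}

Apply Proposition \ref{prop:BvH} to $H=A_{0}\otimes1+A_{1}\otimes\widetilde X+A_{1}^{*}\otimes\widetilde X^{*}$, with one summand for each entry of $\widetilde X$. Here $\sigma\leq C$, $v^{2}\leq Ck/N$ and $R\leq CN^{-\kappa}$. For $k\leq N^{a}$ and $t=N^{3a}$, the error is $O(N^{-4a/3})$. The admissible pairs $(A_{0},A_{1})$ have an $N^{-1}$-net of cardinality at most $\exp(CN^{2a}\log N)$. By a union bound, the estimate holds at all points of these nets with high probability.

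To identify the free model, choose matrices $B_{\alpha}$ such that $\sum_{\alpha}g_{\alpha}B_{\alpha}$, with independent real standard Gaussians $g_{\alpha}$, has the same real covariance as $\widetilde X$. Then $H_{\mathrm{free}}$ is the same pencil evaluated at $S_{1}+S_{2}^{*}$, where
\begin{align*}
S_{1}=\sum_{\alpha}B_{\alpha}\otimes\ell_{\alpha},\qquad S_{2}=\sum_{\alpha}B_{\alpha}^{*}\otimes\ell_{\alpha},
\end{align*}
and the $\ell_{\alpha}$ are creation operators with $\ell_{\alpha}^{*}\ell_{\beta}=\delta_{\alpha\beta}$. We have
\begin{align*}
S_{1}^{*}S_{1}=\E\widetilde X^{*}\widetilde X=1,\qquad S_{2}^{*}S_{2}=\E\widetilde X\widetilde X^{*}=1,\qquad S_{2}^{*}S_{1}=\E\widetilde X^{2}=\vartheta,
\end{align*}
where $\vartheta=\E\widetilde X_{11}^{2}$ is a scalar with $|\vartheta|\leq1/N$. Thus $S_{1}$ and $S_{2}'=(S_{2}-\bar\vartheta S_{1})/\sqrt{1-|\vartheta|^{2}}$ are isometries with orthogonal ranges, and $\|S_{2}-S_{2}'\|\leq C/N$. By the universal property of the Cuntz--Toeplitz algebra \cite{Cun}, $S_{1}+S_{2}'^{*}$ is the image of $c=\ell_{1}+\ell_{2}^{*}$ under a unital $*$-homomorphism. Hence $\spec H_{\mathrm{free}}$ lies within $C/N$ of the spectrum of the pencil at $c$.

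In particular, the case $k=2$ gives $\|\widetilde X\|\leq3$ with high probability. The spectrum of a self-adjoint operator moves by at most the norm of a self-adjoint perturbation. We may therefore pass from the nets to all coefficients, and by \eqref{eq:trunc} from $\widetilde X$ to $X$. The total error is $O(N^{-4a/3})$, which is less than $N^{-a}$.
\end{proof}

\begin{proof}[Proof of \eqref{A2}]
By Proposition \ref{prop:TV}, Fubini's theorem and Markov's inequality, the set
\begin{align*}
\{|w|\leq5:\|(X-w)^{-1}\|>N^{B}\}
\end{align*}
has area at most $N^{-6}$ with high probability. Assume this and $\|X\|\leq3$. The claim is trivial for $|z|>4$, so let $|z|\leq4$ with $\dist(z,\spec X)\geq N^{-2}$. On the disk $|w-z|\leq N^{-2}/2$,
\begin{align*}
\|(X-w)^{-1}\|\leq\frac{\|X-w\|^{N-1}}{|\det(X-w)|}\leq(16N^{2})^{N}.
\end{align*}
The function $\log\|(X-w)^{-1}\|$ is subharmonic on this disk. Averaging over it gives
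\begin{align*}
\log\|(X-z)^{-1}\|\leq B\log N+\frac{4N^{4}}{\pi}\cdot N^{-6}\cdot N\log(16N^{2})\leq(B+1)\log N.
\end{align*}
Thus \eqref{A2} holds with $b=B+1$.
\end{proof}

\end{document}
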